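\documentclass{amsart}
\title{Dense ideals and the size of the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\p}{\mathcal{P}}
\DeclareMathOperator{\den}{d}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\cov}{cov}
\newcommand{\NS}{\mathrm{NS}}

\begin{document}

\begin{abstract}
We prove that if the nonstationary ideal on $\omega_1$ is $\omega_1$-dense, then $2^\omega = 2^{\omega_1} = \omega_2$, answering a question of Woodin. The same hypothesis yields a $\Delta_1$ wellordering of $H_{\omega_2}$, and a set $A \subseteq \omega_1$ such that every inner model of ZFC that contains $A$ and computes $\omega_2$ correctly contains all subsets of $\omega_1$.
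\end{abstract}

\maketitle

An ideal on $\omega_1$ is $\omega_1$-dense when its quotient algebra has a dense subset of size $\omega_1$. A normal ideal of this kind produces an elementary embedding of the universe with critical point $\omega_1$, at no greater cost than that of making $\omega_1$ countable. Conventional large cardinals say nothing about the size of the continuum, and much of the interest in generic embeddings comes from the fact that they sometimes do. Woodin derived CH from a uniform, countably complete, $\omega_1$-dense ideal on $\omega_2$ (see \cite{foreman}). Eskew \cite{eskew} extended this to obtain blocks of instances of GCH from dense ideals on larger cardinals, and Eskew and Hayut \cite{EH} showed that all successors of regular cardinals can carry dense ideals simultaneously, in a form that implies the full GCH. These arguments give no upper bound on the continuum from an ideal on $\omega_1$ alone.

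The most natural such ideal is the nonstationary ideal $\NS_{\omega_1}$. Shelah \cite{shelah} proved that its $\omega_1$-density refutes CH. Woodin \cite{woodin} proved the hypothesis consistent by forcing with $\mathbb{Q}_{\max}$ over a model of determinacy, and Lietz \cite{lietz} forced it from large cardinals. The continuum is $\omega_2$ in these models, and Woodin asked whether it has to be. As far as we know, no upper bound on the continuum had been derived from this hypothesis. None follows from saturation alone, which is preserved by adding any number of Cohen reals.

Here we answer the question by proving in ZFC that
\[ \NS_{\omega_1} \text{ is } \omega_1\text{-dense} \quad \Longrightarrow \quad 2^\omega = 2^{\omega_1} = \omega_2 \]
(Theorem~\ref{main}). More generally, if $\NS_{\omega_1}$ is saturated and its quotient algebra has density $d < \aleph_\omega$, then $2^{\omega_1} = \max(\omega_2,d)$ (Theorem~\ref{formula}). We also show that when $\NS_{\omega_1}$ is $\omega_1$-dense, every subset of $\omega_1$ is constructible from one fixed $A \subseteq \omega_1$ together with any witness to the value of $\omega_2$, and that $H_{\omega_2}$ has a wellordering which is $\Delta_1$ in parameters (Theorem~\ref{wellorder}). Thus a single hypothesis on the nonstationary ideal has consequences parallel to those derived from bounded forcing axioms by Moore \cite{moore} and by Caicedo and Veli\v{c}kovi\'c \cite{CV}.

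The proof is short and has two parts. First, if an ideal is dense, then almost every value of a real-valued function can be computed from the earlier values of the function and one set of measure one. By diagonalizing against these computations, we bound the continuum by the number of sets needed to generate the ideal. Second, an argument of Cummings and Shelah \cite{CS} shows that a saturated nonstationary ideal is generated by $\omega_2$ sets. The first part applies to dense ideals on every successor cardinal, but the second uses the closure of clubs. We do not settle whether an arbitrary $\omega_1$-dense ideal bounds the continuum; the last section contains what we can prove in that generality.

\section{Preliminaries}

We recall the facts we need about normal ideals and constructibility. Proofs of those stated without proof can be found in \cite{foreman} and \cite{jech}. Throughout, $\mu$ is an infinite cardinal and $\kappa = \mu^+$. By a real we mean a subset of $\omega$.

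\subsection{Ideals}

All ideals on $\kappa$ are assumed to be proper and to contain the bounded sets. We write $I^+$ for the sets not in $I$, $I^*$ for the filter dual to $I$, and $A \subseteq_I B$ when $A \setminus B \in I$. A property holds for \emph{almost all} $\xi$ if it holds on a set in $I^*$. For $S \in I^+$, let $I {\restriction} S = \{ A : A \cap S \in I \}$. A normal ideal is $\kappa$-complete, and its dual filter contains every club.

Given a sequence $\langle D_\alpha : \alpha < \kappa \rangle$ of subsets of $\kappa$ and a set $a \subseteq \kappa$, let
\[ \nabla_{\alpha \in a} D_\alpha = \{ \xi < \kappa : (\exists \alpha \in a \cap \xi)\ \xi \in D_\alpha \}. \]

\begin{proposition}
\label{lub}
If $I$ is normal, then $[\nabla_{\alpha \in a} D_\alpha]_I$ is the least upper bound of $\{ [D_\alpha]_I : \alpha \in a \}$ in $\p(\kappa)/I$.
\end{proposition}

A family $\mathcal{D} \subseteq I^+$ is \emph{dense} if for each $A \in I^+$ there is $D \in \mathcal{D}$ with $D \subseteq_I A$. The least size of a dense family is $\den(I)$, and $I$ is \emph{$\kappa$-dense} if $\den(I) \leq \kappa$. We call $I$ \emph{saturated} if $\p(\kappa)/I$ has no antichain of size $\kappa^+$. Every $\kappa$-dense ideal is saturated. A \emph{base} for $I^*$ is a family $\mathcal{E} \subseteq I^*$ such that every member of $I^*$ contains a member of $\mathcal{E}$. The least size of a base is $\gen(I)$; it is always infinite.

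Let $\cov(\lambda,\kappa)$ be the least size of a $\subseteq$-cofinal subset of $[\lambda]^{\leq\kappa}$. We have $\cov(\kappa,\kappa) = 1$, and an easy induction gives $\cov(\kappa^{+n},\kappa) \leq \kappa^{+n}$ for $n < \omega$.

\subsection{Canonical functions}

Let $\vec e = \langle e_\gamma : \gamma < \kappa^+ \rangle$ be such that $e_\gamma : \kappa \to \gamma+1$ is a surjection for each $\gamma$. The $\gamma$th \emph{canonical function} $f_\gamma : \kappa \to \kappa$ is given by $f_\gamma(\xi) = \ot(e_\gamma[\xi] \cap \gamma)$. Modulo the club filter, $f_\gamma$ does not depend on $\vec e$. If $\gamma < \delta$, then $f_\gamma(\xi) < f_\delta(\xi)$ on a club. Observe also that every set in $[\kappa^+]^{<\kappa}$ is contained in $e_\delta[\eta]$ for some $\delta < \kappa^+$ and $\eta < \kappa$.

\begin{theorem}
\label{ult}
Suppose $I$ is a normal saturated ideal on $\kappa$ and $G \subseteq \p(\kappa)/I$ is generic. Then the ultrapower of $V$ by $G$ is wellfounded. If $j : V \to M$ is the associated embedding, then $j$ has critical point $\kappa$, $j(\kappa) = (\kappa^+)^V$, and $[f_\gamma]_G = \gamma$ for all $\gamma < (\kappa^+)^V$.
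\end{theorem}

\begin{corollary}
\label{canon}
Suppose $I$ is a normal saturated ideal on $\kappa$ and $g : \kappa \to \kappa$.
\begin{enumerate}[(1)]
\item There is $\gamma < \kappa^+$ such that $\{ \xi : g(\xi) = f_\gamma(\xi) \} \in I^+$.
\item There is $\delta < \kappa^+$ such that $\{ \xi : g(\xi) < f_\delta(\xi) \} \in I^*$.
\end{enumerate}
\end{corollary}

\begin{proof}
It is forced that $[g]_G < (\kappa^+)^V$. For (1), take any possible value $\gamma$ of $[g]_G$. By saturation there are at most $\kappa$ possible values, and for (2) we take $\delta$ above all of them.
\end{proof}

We include the proof of the following theorem, since we will later adapt it to inner models.

\begin{theorem}[Jech--Prikry \cite{JP}]
\label{jp}
If $\kappa$ carries a normal saturated ideal, then $2^\kappa \leq \kappa^+ \cdot \cov(2^\mu,\kappa)$.
\end{theorem}

\begin{proof}
Let $I$ be such an ideal. There are $2^\mu$ bounded subsets of $\kappa$, so there is a family $\mathcal{K}$ of $\cov(2^\mu,\kappa)$ functions with domain $\kappa$ such that any $\kappa$ many bounded sets lie in the range of a single $K \in \mathcal{K}$. Given $Y \subseteq \kappa$, choose $K \in \mathcal{K}$ and $g : \kappa \to \kappa$ such that $K(g(\xi)) = Y \cap \xi$ for all $\xi$. By Corollary~\ref{canon}, there is $\gamma < \kappa^+$ such that $S_Y = \{ \xi : K(f_\gamma(\xi)) = Y \cap \xi \} \in I^+$. If distinct sets $Y,Y'$ are assigned the same pair $(K,\gamma)$, then $S_Y \cap S_{Y'}$ is bounded. By saturation, each pair is assigned to at most $\kappa$ sets.
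\end{proof}

\subsection{Inner models}

The symbols $\omega_1$ and $\omega_2$ always denote the cardinals of $V$. An inner model $W$ of ZFC is \emph{correct about $\omega_2$} if $\omega_2^W = \omega_2$. In that case $\omega_1^W = \omega_1$ as well, so $W$ contains a sequence $\vec e$ as above for $\kappa = \omega_1$, together with the associated canonical functions. We will use the following consequence of condensation.

\begin{lemma}
\label{cond}
If $X \subseteq \omega_2$, then every subset of $\omega_1$ in $L[X]$ belongs to $L_{\omega_2}[X]$. In particular, $L[X]$ contains a surjection from $\omega_2$ onto $\p(\omega_1) \cap L[X]$.
\end{lemma}

\section{Bounding the continuum}

Besides Theorem~\ref{jp}, the main known results on the influence of $\NS_{\omega_1}$ over the continuum are the following. They give lower bounds, or show that no upper bound is possible.

\begin{enumerate}[(1)]
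\item (Shelah \cite{shelah}) If $\NS_{\omega_1}$ is $\omega_1$-dense, then $2^\omega = 2^{\omega_1}$.
\item (Woodin \cite{woodin}) If $\NS_{\omega_1}$ is saturated and there is a measurable cardinal, then $\boldsymbol{\delta}^1_2 = \omega_2$, so CH fails.
\item (Baumgartner--Taylor \cite{BT}) If $\NS_{\omega_1}$ is saturated, then it remains so after adding any number of Cohen reals.
\end{enumerate}

The problem of an upper bound appears among the questions in \cite[Chapter 11]{woodin}.

\begin{question}[Woodin]
Suppose $\NS_{\omega_1}$ is $\omega_1$-dense. Must $2^\omega = \omega_2$?
\end{question}

\subsection{Predicting a function from its past}

Modulo a normal $\kappa$-dense ideal, each subset $A$ of $\kappa$ is the diagonal union of the members of the dense family that lie below it. This is also the starting point for Shelah's theorem (1), where it is combined with the weak diamond of \cite{DS}. Our observation is that the relevant members of the dense family can be read off from $A \cap \xi$, provided we know a set of measure one on which the representation is exact.

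\begin{definition}
Suppose $\vec D = \langle D_\alpha : \alpha < \kappa \rangle$ is a sequence of subsets of $\kappa$, $E \subseteq \kappa$, $\xi < \kappa$, and $g : \xi \to \p(\mu)$. The \emph{prediction} $\Phi(\vec D,E,g)$ is the set of all $i < \mu$ for which there is $\alpha < \xi$ such that:
\begin{enumerate}[(a)]
\item $\xi \in D_\alpha$, and
\item $i \in g(\eta)$ for every $\eta \in D_\alpha \cap E$ with $\alpha < \eta < \xi$.
\end{enumerate}
\end{definition}

Note that $\Phi(\vec D,E,g)$ belongs to any inner model containing $\vec D$, $E$, and $g$.

\begin{lemma}
\label{predict}
Let $I$ be a normal ideal on $\kappa$, let $f : \kappa \to \p(\mu)$, and for $i < \mu$ let $A_i = \{ \xi : i \in f(\xi) \}$. Suppose $\vec D = \langle D_\alpha : \alpha < \kappa \rangle$ is such that for each $i$, $[A_i]_I$ is the least upper bound of $\{ [D_\alpha]_I : D_\alpha \subseteq_I A_i \}$. Then there is $E_0 \in I^*$ such that for every $E \subseteq E_0$ in $I^*$,
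\[ \{ \xi < \kappa : f(\xi) = \Phi(\vec D,E,f {\restriction} \xi) \} \in I^*. \]
\end{lemma}

\begin{proof}
Let $a_i = \{ \alpha : D_\alpha \subseteq_I A_i \}$, and let
\[ E_0 = \{ \xi < \kappa : (\forall i < \mu) ( \xi \in A_i \Leftrightarrow \xi \in \nabla_{\alpha \in a_i} D_\alpha ) \}. \]
By Proposition~\ref{lub} and $\kappa$-completeness, $E_0 \in I^*$. Let $E \subseteq E_0$ be in $I^*$.

If $\alpha \in a_i$, then every $\eta \in D_\alpha \cap E$ above $\alpha$ is in $A_i$, by the definition of $E_0$. If $\alpha \notin a_i$, then $(D_\alpha \cap E) \setminus A_i$ is $I$-positive, so we may choose an element $w(\alpha,i) > \alpha$ of it. Let $C$ be the set of $\xi < \kappa$ such that $w(\alpha,i) < \xi$ whenever $\alpha < \xi$, $i < \mu$, and $\alpha \notin a_i$. Since $\mu < \kappa$, $C$ is a club. For $\xi \in C$, $\alpha < \xi$, and $i < \mu$, we have just seen that
\[ \alpha \in a_i \quad \Longleftrightarrow \quad i \in f(\eta) \text{ for every } \eta \in D_\alpha \cap E \text{ with } \alpha < \eta < \xi. \]
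Hence for $\xi \in C$,
\[ \Phi(\vec D,E,f {\restriction} \xi) = \{ i < \mu : \xi \in \nabla_{\alpha \in a_i} D_\alpha \}. \]
If also $\xi \in E_0$, then the right side is $f(\xi)$.
\end{proof}

The club $C$ in this proof depends on $f$ and $E$, but it plays no part in the definition of the prediction. So we need not anticipate it when we diagonalize.

\begin{theorem}
\label{bound}
If $I$ is a normal saturated ideal on $\kappa = \mu^+$, then
\[ 2^\mu \leq \gen(I) \cdot \cov(\den(I),\kappa). \]
In particular, if $I$ is normal and $\kappa$-dense, then $2^\mu \leq \gen(I)$.
\end{theorem}

\begin{proof}
Let $\mathcal{E}$ be a base for $I^*$ of size $\gen(I)$, and let $\mathcal{D} \subseteq I^+$ be a dense family of size $\den(I)$. Let $\mathcal{K}$ be a set of $\cov(\den(I),\kappa)$ many $\kappa$-sequences from $\mathcal{D}$ such that every subset of $\mathcal{D}$ of size at most $\kappa$ is contained in the range of one of them. Suppose that $2^\mu > |\mathcal{E} \times \mathcal{K}|$. Then we can define $f : \kappa \to \p(\mu)$ by recursion, so that for every $\xi < \kappa$,
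\[ f(\xi) \notin \{ \Phi(\vec D,E,f {\restriction} \xi) : \vec D \in \mathcal{K},\ E \in \mathcal{E} \}. \]
Let $A_i = \{ \xi : i \in f(\xi) \}$. For each $i$ such that $A_i \in I^+$, choose a maximal antichain below $[A_i]_I$ consisting of members of $\mathcal{D}$. By saturation, the union of these antichains has size at most $\kappa$, so it is contained in the range of some $\vec D \in \mathcal{K}$. This $\vec D$ satisfies the hypothesis of Lemma~\ref{predict}. Let $E_0$ be given by the lemma, and choose $E \in \mathcal{E}$ with $E \subseteq E_0$. Then $f(\xi) = \Phi(\vec D,E,f {\restriction} \xi)$ for some $\xi$, contrary to the construction of $f$.
\end{proof}

\subsection{Generating the club filter}

In the rest of this section $\kappa = \omega_1$. The proof of the next lemma is the one used by Cummings and Shelah \cite{CS} to compare domination modulo clubs with eventual domination. They count the countable subsets of a dominating family, which is too wasteful when the continuum is large. For us the point is that it is enough to cover them.

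\begin{lemma}
\label{clubs}
Suppose every function from $\omega_1$ to $\omega_1$ is dominated on a club by a canonical function. Fix a sequence $\vec e$ and the associated canonical functions, and for $\delta < \omega_2$ and $\eta < \omega_1$ let
\[ C_{\delta,\eta} = \{ \xi < \omega_1 : \xi > \eta \text{ and } (\forall \gamma \in e_\delta[\eta])\ f_\gamma[\xi] \subseteq \xi \}. \]
Then the sets $C_{\delta,\eta}$ form a base for the club filter.
\end{lemma}

\begin{proof}
Each $C_{\delta,\eta}$ is a club, since $e_\delta[\eta]$ is countable. Let $C_0$ be any club. Given a club $C_n$, let $g_n(\alpha) = \min(C_n \setminus (\alpha+1))$, and choose $\gamma_n < \omega_2$ and a club $C_{n+1} \subseteq C_n$ such that $g_n(\alpha) \leq f_{\gamma_n}(\alpha)$ for all $\alpha \in C_{n+1}$. Choose $\delta < \omega_2$ above all the $\gamma_n$, and then choose $\eta \in \bigcap_n C_n$ so large that $\{ \gamma_n : n < \omega \} \subseteq e_\delta[\eta]$.

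We claim that $C_{\delta,\eta} \subseteq C_0$. Suppose $\xi \in C_{\delta,\eta} \setminus C_0$. For each $n$, the closed set $C_n$ contains $\eta$ and omits $\xi$, so $C_n \cap \xi$ has a largest element $\alpha_n$, and $g_n(\alpha_n) > \xi$. The sequence $\langle \alpha_n : n < \omega \rangle$ is nonincreasing, so $\alpha_n = \alpha_{n+1}$ for some $n$. Then $\alpha_n \in C_{n+1}$, and hence $f_{\gamma_n}(\alpha_n) \geq g_n(\alpha_n) > \xi$. This is impossible, because $\alpha_n < \xi$ and $\xi$ is closed under $f_{\gamma_n}$.
\end{proof}

\begin{corollary}
\label{base}
Suppose $\NS_{\omega_1}$ is saturated.
\begin{enumerate}[(1)]
\item $\gen(\NS_{\omega_1}) \leq \omega_2$.
\item If $W$ is an inner model of ZFC that is correct about $\omega_2$, then every club in $\omega_1$ contains a club belonging to $W$.
\end{enumerate}
\end{corollary}

\begin{proof}
The hypothesis of Lemma~\ref{clubs} holds by Corollary~\ref{canon}(2), and this gives (1). For (2), choose $\vec e$ in $W$. Then each $C_{\delta,\eta}$ is in $W$.
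\end{proof}

\subsection{The nonstationary ideal}

We can now answer Woodin's question.

\begin{theorem}
\label{main}
If $\NS_{\omega_1}$ is $\omega_1$-dense, then $2^\omega = 2^{\omega_1} = \omega_2$.
\end{theorem}

\begin{proof}
$\NS_{\omega_1}$ is normal and saturated. By Theorem~\ref{bound} and Corollary~\ref{base}, $2^\omega \leq \gen(\NS_{\omega_1}) \leq \omega_2$. By Shelah's theorem, $2^\omega = 2^{\omega_1}$, and $2^{\omega_1} \geq \omega_2$.
\end{proof}

In particular, the $\omega_1$-density of $\NS_{\omega_1}$ implies $\Theta^{L(\mathbb{R})} \leq \omega_3$. If there is also a measurable cardinal, then by Woodin's theorem (2) the continuum is equal to $\boldsymbol{\delta}^1_2$.

The same argument shows that for a saturated nonstationary ideal, the value of $2^{\omega_1}$ is controlled by the density of the quotient algebra.

\begin{theorem}
\label{formula}
Suppose $\NS_{\omega_1}$ is saturated and $2 \leq n < \omega$. If there is a normal ideal $I$ on $\omega_1$ with $\den(I) \leq \omega_n$, then $2^{\omega_1} \leq \omega_n$. Consequently, if $\den(\NS_{\omega_1}) < \aleph_\omega$, then
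\[ 2^{\omega_1} = \max(\omega_2, \den(\NS_{\omega_1})). \]
\end{theorem}

\begin{proof}
Take a maximal family of stationary sets in $I$ with pairwise nonstationary intersections. It has size at most $\omega_1$, so its diagonal union $T$ is in $I$. By maximality, every member of $I$ is contained in $T$ modulo $\NS_{\omega_1}$. Thus $I = \NS_{\omega_1} {\restriction} S$, where $S = \omega_1 \setminus T$. It follows that $I$ is saturated, and by Corollary~\ref{base} that $\gen(I) \leq \omega_2$. Theorem~\ref{bound} gives $2^\omega \leq \omega_2 \cdot \cov(\omega_n,\omega_1) \leq \omega_n$, and Theorem~\ref{jp} then gives $2^{\omega_1} \leq \omega_n$. For the last statement, apply this to $I = \NS_{\omega_1}$, and note that $\omega_2$ and $\den(\NS_{\omega_1})$ are both at most $2^{\omega_1}$.
\end{proof}

So the saturation of $\NS_{\omega_1}$ is consistent with a large continuum only because the forcing that enlarges the continuum also enlarges the density of the quotient algebra.

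\section{Inner models and wellorderings}

The proof of Theorem~\ref{main} uses only that there are few predictions. If we keep track of where the predictions lie, we get a description of all the subsets of $\omega_1$. Throughout this section we assume that $\NS_{\omega_1}$ is $\omega_1$-dense, and we fix a sequence $\vec D = \langle D_\alpha : \alpha < \omega_1 \rangle$ enumerating a dense family of stationary sets.

\begin{lemma}
\label{onereal}
Suppose $X \subseteq \omega_2$, $\vec D \in L[X]$, and $L[X]$ is correct about $\omega_2$. Then there is a real $r$ such that $\p(\omega_1) \subseteq L[X,r]$.
\end{lemma}

\begin{proof}
First we find a real $r$ such that $L[X,r]$ contains all reals. Suppose there is none. Define $f : \omega_1 \to \p(\omega)$ recursively as follows. Given $f {\restriction} \xi$, choose a real $r_\xi$ such that $f {\restriction} \xi \in L[r_\xi]$, and let $f(\xi)$ be a real not in $L[X,r_\xi]$. Since $\vec D$ is dense, it satisfies the hypothesis of Lemma~\ref{predict} for $f$ and $\NS_{\omega_1}$. Let $E_0$ be given by that lemma. By Corollary~\ref{base}, there is a club $E \subseteq E_0$ in $L[X]$. Then for some $\xi$,
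\[ f(\xi) = \Phi(\vec D,E,f {\restriction} \xi) \in L[X,r_\xi], \]
a contradiction.

Now let $W = L[X,r]$ contain all reals. $W$ is correct about $\omega_2$, so it contains every bounded subset of $\omega_1$. By Lemma~\ref{cond}, there is an enumeration $\langle y_\beta : \beta < \omega_2 \rangle \in W$ of these bounded sets. Choose $\vec e$ and the canonical functions in $W$.

Let $Y \subseteq \omega_1$ be arbitrary. Take $\delta < \omega_2$ such that each $Y \cap \xi$ is enumerated below $\delta$, and let $K(\alpha) = y_{e_\delta(\alpha)}$. Then $K \in W$, and there is $g : \omega_1 \to \omega_1$ such that $K(g(\xi)) = Y \cap \xi$ for all $\xi$. By Corollary~\ref{canon}(1), $g$ agrees with some $f_\gamma$ on a stationary set. By density and Corollary~\ref{base}, this stationary set contains $D_\alpha \cap C$ for some $\alpha < \omega_1$ and some club $C \in W$. Therefore
\[ Y = \bigcup \{ K(f_\gamma(\xi)) : \xi \in D_\alpha \cap C \} \in W. \qedhere \]
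\end{proof}

The real $r$ cannot be omitted. Adding one Cohen real preserves $\omega_2$ and the density of $\vec D$ (see \cite[Section 3.1]{eskew}), and in such an extension we may take $X$ from the ground model.

Next we find a canonical $X$ to which Lemma~\ref{onereal} applies. Let $\mathbb{Q}$ be the preorder on $\omega_1$ in which $\alpha \leq \beta$ when $D_\alpha \setminus D_\beta$ is nonstationary. Fix $B \subseteq \omega_1$ such that $\vec D,\mathbb{Q} \in L[B]$ and $\omega_1^{L[B]} = \omega_1$. Define
\[ P = \{ (\alpha,\gamma) \in \omega_1 \times \omega_2 : \{ \xi \in D_\alpha : f_\gamma(\xi) \notin B \} \text{ is nonstationary} \}. \]
This set does not depend on the choice of canonical functions. We identify the pair $(B,P)$ with a subset of $\omega_2$ in the usual way.

\begin{lemma}
\label{least}
$L[B,P]$ is correct about $\omega_2$, and it is contained in every inner model of ZFC that contains $B$ and is correct about $\omega_2$.
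\end{lemma}

\begin{proof}
Let $N = L[B,P]$. Let $G \subseteq \p(\omega_1)/\NS_{\omega_1}$ be generic over $V$, and let $j : V \to M$ be the associated embedding. The set $H = \{ \alpha : [D_\alpha] \in G \}$ is $\mathbb{Q}$-generic over $V$, and hence over $N$. By Theorem~\ref{ult}, $j(B) \subseteq \omega_2^V$, and $\gamma \in j(B)$ iff the class of $\{ \xi : f_\gamma(\xi) \in B \}$ is in $G$. By the density of $\vec D$ and the genericity of $G$,
\[ j(B) = \{ \gamma : (\exists \alpha \in H)\ (\alpha,\gamma) \in P \} \in N[H]. \]
By elementarity, every ordinal below $j(\omega_1^V) = \omega_2^V$ is countable in $L[j(B)]$, and thus in $N[H]$. On the other hand, $\mathbb{Q}$ has size $\omega_1^V = \omega_1^N$ in $N$, so $\omega_2^N$ is uncountable in $N[H]$. Hence $\omega_2^N = \omega_2^V$.

Now suppose $W$ is an inner model of ZFC that contains $B$ and is correct about $\omega_2$. Then $W$ contains $\vec D$ and a sequence of canonical functions. By Corollary~\ref{base}, a subset of $\omega_1$ in $W$ is nonstationary in $W$ iff it is nonstationary in $V$. So the definition of $P$, evaluated in $W$, yields $P$. Thus $P \in W$ and $N \subseteq W$.
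\end{proof}

\begin{theorem}
\label{wellorder}
Suppose $\NS_{\omega_1}$ is $\omega_1$-dense.
\begin{enumerate}[(1)]
\item There is $A \subseteq \omega_1$ such that $\p(\omega_1) \subseteq W$ whenever $W$ is an inner model of ZFC that contains $A$ and is correct about $\omega_2$.
\item There is a wellordering of $H_{\omega_2}$ of length $\omega_2$ that is $\Delta_1$-definable over $(H_{\omega_2},\in)$ with parameters.
\item $L(\p(\omega_1))$ satisfies the axiom of choice.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas~\ref{onereal} and \ref{least}, there is a real $r$ such that $\p(\omega_1) \subseteq L[B,P,r]$. Let $A \subseteq \omega_1$ code $B$ and $r$. If $W$ is as in (1), then $P \in W$ by Lemma~\ref{least}, so $\p(\omega_1) \subseteq L[A,P] \subseteq W$.

For (2), we first check that $P$ is $\Delta_1$ over $H_{\omega_2}$ in the parameters $\omega_1$, $B$, and $\vec D$. We have $(\alpha,\gamma) \in P$ iff there are a surjection $e : \omega_1 \to \gamma+1$ and a club $C$ such that
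\[ (\forall \xi \in C \cap D_\alpha)\ \ot(e[\xi] \cap \gamma) \in B. \]
By density, $(\alpha,\gamma) \notin P$ iff there are such a surjection $e$, a club $C$, and $\beta < \omega_1$ such that
\[ (\forall \xi \in C \cap D_\beta) ( \xi \in D_\alpha \text{ and } \ot(e[\xi] \cap \gamma) \notin B ). \]
Both conditions are $\Sigma_1$. Since $H_{\omega_2}$ satisfies collection, the function sending $\gamma < \omega_2$ to $L_\gamma[A,P]$ and its canonical wellordering is $\Sigma_1$ over $H_{\omega_2}$ in these parameters and $A$. Every element of $H_{\omega_2}$ is coded by a subset of $\omega_1$, so $H_{\omega_2} = L_{\omega_2}[A,P]$ by Lemma~\ref{cond}. The canonical wellordering of $L_{\omega_2}[A,P]$ is therefore a $\Sigma_1$ wellordering of $H_{\omega_2}$ of length $\omega_2$. Being a linear order, it is $\Delta_1$.

For (3), note that $P \in L(\p(\omega_1))$, since $P$ is definable over $H_{\omega_2}$. Hence $L(\p(\omega_1)) = L[A,P]$.
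\end{proof}

\section{Arbitrary dense ideals}

For a dense ideal other than $\NS_{\omega_1}$, Theorem~\ref{bound} reduces the computation of $2^\kappa$ to counting generators.

\begin{corollary}
\label{general}
Suppose $I$ is a normal $\kappa$-dense ideal on a successor cardinal $\kappa$. If $\gen(I) < \kappa^{+\omega}$, then $2^\kappa = \max(\kappa^+,\gen(I))$. In particular, $2^\kappa = \kappa^+$ iff $I$ is generated by $\kappa^+$ sets.
\end{corollary}

\begin{proof}
Let $\kappa = \mu^+$ and $\theta = \max(\kappa^+,\gen(I))$. Clearly $\theta \leq 2^\kappa$. If $\theta < \kappa^{+\omega}$, then $2^\mu \leq \theta$ by Theorem~\ref{bound}, and $2^\kappa \leq \kappa^+ \cdot \cov(\theta,\kappa) \leq \theta$ by Theorem~\ref{jp}.
\end{proof}

The proof of Lemma~\ref{clubs} breaks down for a general normal ideal, because a set of measure one need not have a largest element below a given point outside it. A different stabilization argument still gives $\omega_2$ many countable sets that guess inside every set of measure one.

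\begin{lemma}
\label{guess}
Suppose $I$ is a normal $\omega_1$-dense ideal on $\omega_1$. There is a family $\mathcal{A}_I$ of at most $\omega_2$ countably infinite sets such that every member of $I^*$ contains a member of $\mathcal{A}_I$.
\end{lemma}

\begin{proof}
Let $\langle D_\alpha : \alpha < \omega_1 \rangle$ be dense in $I^+$, and fix $\vec e$ and the canonical functions. For $E \in I^*$ and $\alpha < \omega_1$, let
\[ E^\alpha = \{ \gamma < \omega_2 : D_\alpha \subseteq_I \{ \xi : f_\gamma(\xi) \in E \} \}. \]
Suppose the lemma fails. We choose sets $E_\beta \in I^*$ for $\beta < \omega_1$ recursively. At stage $\beta$, consider the sets
\[ b(\beta,\alpha,\delta,\eta) = \{ \gamma \in e_\delta[\eta] : (\forall \beta' < \beta)\ \gamma \in E_{\beta'}^\alpha \}, \]
where $\alpha,\eta < \omega_1$ and $\delta < \omega_2$. There are at most $\omega_2$ sets of the form $\{ f_\gamma(\xi) : \gamma \in b(\beta,\alpha,\delta,\eta) \}$ with $\xi < \omega_1$. Let $E_\beta \in I^*$ contain none of those that are infinite.

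Let $E \in I^*$ be the diagonal intersection of the sets $E_\beta$. If $j$ is a generic embedding given by $I$, then $j(E)$ is unbounded in $\omega_2^V$, and by density $j(E) \subseteq \bigcup_\alpha E^\alpha$. So we may fix $\alpha$ such that $E^\alpha$ is unbounded in $\omega_2$. If $\gamma \geq \omega_1$ and $\beta < \omega_1$, then $f_\gamma(\xi) > \beta$ for almost all $\xi$. Since $E \setminus (\beta+1) \subseteq E_\beta$, it follows that $E^\alpha \setminus \omega_1 \subseteq E_\beta^\alpha$ for all $\beta$.

Choose $\delta$ and $\eta$ such that $e_\delta[\eta]$ contains infinitely many elements of $E^\alpha \setminus \omega_1$, and let $b_\beta = b(\beta,\alpha,\delta,\eta)$. The sets $b_\beta$ form a nonincreasing $\omega_1$-sequence of countably infinite sets, so $b_\beta = b_{\beta+1}$ for some $\beta$. This means that $b_\beta \subseteq E_\beta^\alpha$. By countable completeness, there is $\xi \in D_\alpha$ such that the ordinals $f_\gamma(\xi)$, for $\gamma \in b_\beta$, are distinct and all belong to $E_\beta$. This contradicts the choice of $E_\beta$.
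\end{proof}

\begin{theorem}
If there is a normal $\omega_1$-dense ideal on $\omega_1$, then there is a family of at most $\omega_2$ countably infinite sets such that every uncountable subset of $\omega_1$ contains one of them.
\end{theorem}

\begin{proof}
Let $I$ be such an ideal, with dense family $\langle D_\alpha : \alpha < \omega_1 \rangle$. Each $I_\alpha = I {\restriction} D_\alpha$ is normal and $\omega_1$-dense. We show that the infinite sets of the form $f_\gamma[a]$, where $\gamma < \omega_2$ and $a \in \bigcup_\alpha \mathcal{A}_{I_\alpha}$, are as required. Let $X \subseteq \omega_1$ be uncountable, and let $g(\xi) = \min(X \setminus \xi)$. Then $g$ is injective on the club $C$ of its closure points. By Corollary~\ref{canon}(1) and density, there are $\gamma$ and $\alpha$ such that $\{ \xi \in C : g(\xi) = f_\gamma(\xi) \} \in I_\alpha^*$. This set contains some $a \in \mathcal{A}_{I_\alpha}$, and $f_\gamma[a] = g[a]$ is an infinite subset of $X$.
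\end{proof}

The countable sets supplied by Lemma~\ref{guess} need not contain the witnesses $w(\alpha,i)$ used in Lemma~\ref{predict}, so this does not bound the continuum. By Corollary~\ref{general}, the remaining problem can be put in either of two equivalent forms.

\begin{question}
Does the existence of a normal $\omega_1$-dense ideal on $\omega_1$ imply $2^{\omega_1} = \omega_2$? Equivalently, is every such ideal generated by $\omega_2$ sets?
\end{question}

We also do not know whether the $\omega_1$-density of $\NS_{\omega_1}$ implies $\boldsymbol{\delta}^1_2 = \omega_2$ without a further large cardinal assumption.

\end{document}
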